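\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Coherent states beyond the discrete series]{The generalized Wehrl inequality\\ beyond the discrete series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider coherent states generated by a one-dimensional $K$-type in an irreducible unitary representation of a simple Lie group of real rank one. We prove that they maximize every convex functional of the Husimi function if and only if no two of them are orthogonal, and we find all maximizers. For SU(1,1) and its covering groups this decides the generalized Wehrl conjecture in every irreducible unitary representation, and extends the theorems of Kulikov and Frank to the complementary series. If the criterion is met and the representation is not square integrable, coherent states maximize every nondecreasing functional. The proof uses a sharp two-parameter Hardy--Littlewood--Sobolev inequality on the complex sphere. For spaces of nonconstant curvature it also uses a recent isoperimetric theorem of Kalaj.
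\end{abstract}

\maketitle

\section{Introduction and main results}

A family of coherent states $\psi_x$ turns a density matrix $\rho$, that is, an operator $\rho\geq0$ with $\Tr\rho=1$, into the Husimi function $x\mapsto\langle\psi_x,\rho\psi_x\rangle$. The generalized Wehrl conjecture says that this function is most concentrated when $\rho$ projects onto a coherent state, concentration being measured by the integral of an arbitrary convex function.

For the Heisenberg group and the entropy, this was conjectured by Wehrl \cite{We} and proved by Lieb \cite{Li1}. Lieb and Solovej \cite{LS} treated all convex functions for the Heisenberg group and SU(2), and Kulikov \cite{Ku} did so for the discrete series of SU(1,1) and for the affine group. Frank \cite{Fr} gave a common proof of these results and determined the optimizers; see also \cite{KNOT}. Later work includes stability estimates \cite{FNT} and the extension to the scalar holomorphic discrete series of SU($n$,1). Li and Su \cite{LiSu} and Singh \cite{Si} reduced the latter to an isoperimetric inequality, which has since been proved by Kalaj \cite{Ka}.

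In all these cases the coherent states come from an extremal weight vector, so that the coherent state transform is an analytic function times a weight. Already for SU(1,1) this leaves out the complementary series, the principal series and all other weight vectors. In this paper we decide the conjecture for all of them.

Let $G$ be a connected simple Lie group of real rank one, possibly with infinite center. Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be a Cartan decomposition and $K$ the connected subgroup with Lie algebra $\mathfrak k$. Then $X=G/K$ is a real, complex or quaternionic hyperbolic space or the octonionic hyperbolic plane. We write $o=eK$ and denote the Riemannian measure by $m$. Throughout, $\pi$ is a nontrivial irreducible unitary representation of $G$ on $\cH$, and $\psi_o\in\cH$ is a unit vector with
$$
\pi(k)\psi_o=\chi(k)\psi_o\qquad\text{for all}\ k\in K
$$
for some character $\chi$. The coherent states are the vectors $\psi_x=\pi(g)\psi_o$, $x=gK$, which are defined up to a phase. We call $\rho$ \emph{coherent} if $\rho=|\psi_x\rangle\langle\psi_x|$ for some $x$.

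\begin{theorem}\label{main}
The following are equivalent.
\begin{enumerate}
\item[(i)] For every continuous convex $\Phi:[0,1]\to\R$ with $\Phi(0)=0$ and every density matrix $\rho$,
\begin{equation}\label{eq:main}
\int_X\Phi(\langle\psi_x,\rho\psi_x\rangle)\,dm(x)\leq\int_X\Phi(|\langle\psi_x,\psi_o\rangle|^2)\,dm(x)\,.
\end{equation}
\item[(ii)] $\langle\psi_x,\psi_y\rangle\neq0$ for all $x,y\in X$.
\end{enumerate}
If these conditions hold, $\Phi$ is not linear and the right side of \eqref{eq:main} is finite, then equality holds if and only if $\rho$ is coherent.
\end{theorem}

Husimi functions vanish at infinity and $\Phi$ has a fixed sign near $0$, so the integrals exist in $[-\infty,\infty]$. We call $\pi$ \emph{square integrable} if $\int_X|\langle\psi_x,\psi_o\rangle|^2\,dm<\infty$. For the other representations convexity is not needed.

\begin{theorem}\label{main2}
Assume \emph{(ii)} and assume that $\pi$ is not square integrable. If the density matrix $\rho$ is not coherent, then
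$$
m(\{x:\langle\psi_x,\rho\psi_x\rangle>t\})<m(\{x:|\langle\psi_x,\psi_o\rangle|^2>t\})\qquad\text{for all}\ 0<t<1\,.
$$
Hence \eqref{eq:main} holds for every nondecreasing $\Phi$ with $\Phi(0)=0$. If its right side is finite and nonzero, equality holds only for coherent $\rho$.
\end{theorem}

Condition (ii) can be made explicit; see Subsection \ref{sec:list}. If $\chi$ is trivial, it holds exactly for the spherical complementary series, including its endpoint when that is nontrivial, and for the spherical principal series with parameter zero. A nontrivial $\chi$ can occur only for $\mathfrak g=\mathfrak{su}(n,1)$. There $X$ is the unit ball of $\C^n$, and (ii) holds exactly when
\begin{equation}\label{eq:list}
|\langle\psi_z,\psi_o\rangle|=(1-|z|^2)^{\frac{a+b}2}\,{}_2F_1(a,b;n;|z|^2)
\end{equation}
with $a,b\geq0$, $a+b>0$, and either $ab=0$ or $a+b\leq n$. All these parameters occur for the universal covering group \cite{Pu,Kr}.

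For $n=1$, the results of \cite{Ku,Fr} on SU(1,1) and the affine group are the cases $ab=0$, $a+b\geq1$. The complementary series fills the open triangle $a,b>0$, $a+b<1$, where the transform is not analytic. For every principal series with nonzero parameter, however small, the conjecture is false.

Theorem \ref{main2} also answers a question raised in \cite{Fr} about the affine coherent states
$$
\psi_{y,x}(k)=2^\beta\Gamma(2\beta)^{-\frac12}y^\beta k^{\beta-\frac12}e^{-yk+ixk}\,,\qquad y>0\,,\ x\in\R\,,
$$
in $L^2(\R_+)$ when $\beta<\frac12$.

\begin{corollary}\label{affine}
Let $0<\beta\leq\frac12$ and let $\Phi:[0,1]\to\R$ be nondecreasing with $\Phi(0)=0$. For every density matrix $\rho$ on $L^2(\R_+)$,
$$
\iint_{\R_+\times\R}\Phi(\langle\psi_{y,x},\rho\psi_{y,x}\rangle)\,\frac{dy\,dx}{y^2}\leq\frac{2\pi}\beta\int_0^1\Phi(t)\,t^{-\frac1{2\beta}-1}\,dt\,.
$$
If the right side is finite and nonzero, equality holds if and only if $\rho$ is coherent.
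\end{corollary}

For pure states, the inequality in this corollary can also be obtained by combining Kulikov's theorem on Hardy spaces \cite{Ku} with the contractive embedding of Llinares \cite{Ll}; see also \cite{BKSZ}.

Our proof has two main ingredients. The first, in Section \ref{sec:eigen}, extends Kulikov's monotonicity theorem from analytic functions to vector-valued eigenfunctions of a magnetic Laplacian. Comparing level sets through the isoperimetric inequality goes back to Talenti \cite{Ta} and, for eigenfunctions, to Chiti \cite{Ch}; Nicola and Tilli \cite{NT} brought the method to coherent states. We estimate the phase by its circulation around level sets, an idea of Erd\H os \cite{Er}, and arrive at a pair of Riccati inequalities.

Without square integrability, monotonicity only reduces the problem to an inequality on the boundary of $X$. The second ingredient, in Section \ref{sec:hls}, is this inequality. For trivial $\chi$ it is a known sharp Hardy--Littlewood--Sobolev inequality. For nontrivial $\chi$ we prove it with the second variation method of Frank and Lieb \cite{FL}, in the subcritical form of Hang and Yang \cite{HY}. Section \ref{sec:proofs} combines the two ingredients, and Section \ref{sec:fk} contains a Faber--Krahn-type consequence.

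When $X$ has constant curvature, in particular for SU(1,1), the isoperimetric inequality that we use is classical. For the other spaces, our positive results depend on the preprint \cite{Ka}.

\section{Inequalities for eigenfunctions}\label{sec:eigen}

\subsection{Definitions and main result}

Let $d=\dim X$. We normalize the metric so that the sphere of radius $r$ has area
$$
A=c_d\sinh^{d-1}r\,\cosh^{e}r\,,
$$
with $e=0,1,3,7$ in the real, complex, quaternionic and octonionic case, and we put $Q=d-1+e$. We count $\mathfrak{su}(1,1)$ as complex and $\mathfrak{sp}(1,1)$ as real. Let $s=s(r)$ be the volume of the ball of radius $r$. We regard $A$ as a function of $r$ or of $s$, as convenient. The isoperimetric inequality states:
\begin{quote}
\emph{A set of finite perimeter and volume $s\in(0,\infty)$ in $X$ has perimeter at least $A(s)$, with equality only if it is a ball up to a null set.}
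\end{quote}
This is due to Schmidt \cite{Sc} for constant curvature and is \cite[Theorem 1.1]{Ka} in general.

Inner products are antilinear in the first argument. We use the following standard facts \cite{Kn}: the vector $\psi_o$ is analytic, the Casimir element acts as a scalar, and $\chi$ has multiplicity one in $\pi$. Moreover, $|\langle\psi_x,\psi\rangle|\to0$ as $x\to\infty$ for every $\psi\in\cH$. This is the Howe--Moore theorem \cite{HM} applied to $\pi\otimes\overline\pi$, which is a representation of the adjoint group without invariant vectors.

Let $\Sph$ be the unit sphere of $\mathfrak p$ with its invariant probability measure $d\omega$. We write $r\omega$ for the point $\exp(r\omega)K$ and fix phases by $\psi_{r\omega}=\pi(\exp r\omega)\psi_o$. Since $K$ acts transitively on $\Sph$,
$$
\phi(r):=\langle\psi_o,\psi_{r\omega}\rangle
$$
does not depend on $\omega$. Replacing $\omega$ by $-\omega$ shows that $\phi$ is real. Thus (ii) means that $\phi>0$. By multiplicity one,
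\begin{equation}\label{eq:mean}
\int_\Sph\psi_{r\omega}\,d\omega=\phi(r)\psi_o\,.
\end{equation}

If $\chi$ is trivial, then $\langle\psi_x,\psi_y\rangle=\phi(\dist(x,y))$, and we put $\kappa=0$. In the complex case we may take $G$ to be the universal cover of SU($n$,1). We identify $\omega\in\C^n$ with $\left(\begin{smallmatrix}0&\omega\\ \omega^*&0\end{smallmatrix}\right)\in\mathfrak p$, and $r\omega$ with the point $z=(\tanh r)\omega$ of the unit ball. The lower right matrix entry has a continuous argument $\vartheta$ on $G$ that vanishes at the identity. We have $\vartheta(\exp(r\omega)k)=\vartheta(k)$, and $\chi=e^{i\kappa\vartheta}$ on $K$ for some $\kappa\in\R$. The lower right entry of $\exp(-r\omega)\exp(r'\omega')$ is $\cosh r\cosh r'\,(1-\overline z\cdot z')$. Therefore
\begin{equation}\label{eq:overlap}
\langle\psi_z,\psi_{z'}\rangle=\phi(\dist(z,z'))\,e^{i\kappa\arg(1-\overline z\cdot z')}\,.
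\end{equation}

For a density matrix $\rho$ let
$$
u_\rho(x):=\langle\psi_x,\rho\psi_x\rangle^{1/2}\,,
$$
and let $u_\rho^*$ be its nonincreasing rearrangement on $(0,\infty)$. For coherent $\rho$ we denote this rearrangement by $\phi^*$.

\begin{theorem}\label{mono}
Assume that $\phi>0$ and let $\rho$ be a density matrix. Then $u_\rho^*/\phi^*$ is continuous and nondecreasing on $(0,\infty)$. If it equals $1$ on a nondegenerate interval, then $\rho$ is coherent.
\end{theorem}

\subsection{Proof of Theorem \ref{mono}}

Let $X_1,\ldots,X_d$ be an orthonormal basis of $\mathfrak p$. In the complex case we take $X_j=e_j$ and $X_{n+j}=ie_j$ for $j\leq n$, where $(e_j)$ is the standard basis of $\C^n$. Since the Casimir element and $\mathfrak k$ act on $\psi_o$ by scalars,
$$
\sum_j\pi(X_j)^2\psi_o=-\lambda\psi_o\,,\qquad\lambda=\sum_j\|\pi(X_j)\psi_o\|^2>0\,.
$$
Put $B=2n\kappa$ in the complex case and $B=0$ otherwise. In the complex case the lower right entry of $[X_j,X_{n+j}]$ is $2i$, so this element acts on $\psi_o$ as $2i\kappa$. It follows that $\sum_{j\leq n}\|(\pi(X_j)\pm i\pi(X_{n+j}))\psi_o\|^2=\lambda\pm B$. Thus, in all cases,
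\begin{equation}\label{eq:lambdaB}
\lambda\geq|B|\,.
\end{equation}

\begin{lemma}\label{pde}
Let $T=\ln u_\rho$. On $\{u_\rho>0\}$ there is a smooth vector field $V$ such that $W_\pm:=-\nabla T\pm V$ satisfy
\begin{equation}\label{eq:pde}
\Div W_\pm\leq\lambda\pm B+W_+\cdot W_-\,.
\end{equation}
For $\rho=|\psi_o\rangle\langle\psi_o|$ equality holds, and $W_\pm$ are $K$-invariant and point in the radial direction.
\end{lemma}

\begin{proof}
Write $u=u_\rho$ and $F(g)=\rho^{1/2}\pi(g)\psi_o$, so that $\|F\|=u$. We regard the $X_j$ as left-invariant vector fields on $G$. They compute covariant derivatives on $X$, because the frame defined by $g\exp(tX_j)$ is parallel along the corresponding geodesic. Decompose
$$
X_jF=(X_jT+iw_j)F+uN_j\,,\qquad w_j\in\R\,,\quad N_j\perp F\,.
$$
Since $F(gk)=\chi(k)F(g)$, the $w_j$ are the components of a vector field $w$ on $\{u>0\}$. From $\sum_jX_j^2F=-\lambda F$ we get $\Delta u^2=-2\lambda u^2+2\sum_j\|X_jF\|^2$, that is,
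\begin{equation}\label{eq:lap}
-\Delta T=\lambda+|\nabla T|^2-|w|^2-\sum_j\|N_j\|^2\,.
\end{equation}
Outside the complex case we take $V=0$, and \eqref{eq:pde} follows.

In the complex case we take $V=-Jw$, where $J$ is the complex structure. Then $|V|=|w|$, $V_j=w_{n+j}$ and $V_{n+j}=-w_j$. Differentiating $w_j=u^{-2}\im\langle F,X_jF\rangle$ gives
$$
X_jw_k-X_kw_j=u^{-2}\im\langle F,[X_j,X_k]F\rangle+2\im\langle N_j,N_k\rangle\,.
$$
Hence $\Div V=B+2\sum_{j\leq n}\im\langle N_j,N_{n+j}\rangle$, and so $|\Div V-B|\leq\sum_j\|N_j\|^2$. Together with \eqref{eq:lap} and $W_+\cdot W_-=|\nabla T|^2-|V|^2$, this proves \eqref{eq:pde}.

Now let $\rho=|\psi_o\rangle\langle\psi_o|$. Then all $N_j$ vanish. If $\chi$ is trivial, $F$ is a real multiple of $\psi_o$ and $w=0$. In the complex case $w$ is $K$-invariant, and invariance under the stabilizer of a point forces $w$ into the span of $\partial_r$ and $J\partial_r$. Its radial component vanishes because $\phi$ is real. Thus $V$ is radial.
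\end{proof}

\begin{lemma}\label{model}
Assume that $\phi>0$. For $\rho=|\psi_o\rangle\langle\psi_o|$, let $Z^0_\pm(s)$ be the flux of $W_\pm$ out of the ball of volume $s$ centered at $o$. Then
\begin{equation}\label{eq:model}
\frac{dZ^0_\pm}{ds}=\lambda\pm B+\frac{Z_+^0Z_-^0}{A^2}\,,\qquad Z_\pm^0\geq0\,,\qquad-\frac d{ds}\ln\phi^*=\frac{Z_+^0+Z_-^0}{2A^2}\,.
\end{equation}
The function $\phi$ is strictly decreasing, and
\begin{equation}\label{eq:asymp}
\phi(r)=c\,r^\ell e^{-\alpha r}(1+o(1))\qquad\text{as}\ r\to\infty\,.
\end{equation}
Here $c>0$, $\alpha>0$, $\alpha\geq|\kappa|$ and $\alpha(Q-\alpha)=\lambda-\kappa^2$. The exponent $\ell$ is $0$ or $1$, and it is $0$ unless $\alpha=Q/2$.
\end{lemma}

\begin{proof}
The differential equations follow from the last part of Lemma \ref{pde}. We have $Z_\pm^0=O(s)$, and $s/A^2=O(s^{2/d-1})$ is integrable at $0$. Each equation is therefore a linear equation for $Z_\pm^0$ with locally integrable coefficient $Z^0_\mp/A^2$, zero initial value and, by \eqref{eq:lambdaB}, nonnegative inhomogeneity. This gives $Z^0_\pm\geq0$, and then $Z_\pm^0\geq(\lambda\pm B)s$. Consequently,
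\begin{equation}\label{eq:slope}
-\frac{\phi'(r)}{\phi(r)}=\frac{Z_+^0+Z_-^0}{2A}\geq\frac{\lambda s}A>0\,.
\end{equation}
So $\phi^*(s(r))=\phi(r)$, which yields the last formula in \eqref{eq:model}.

Next, $Z_+^0-Z_-^0=2Bs$ and $Bs/A=\kappa\tanh r$. Adding the two differential equations, we find
\begin{equation}\label{eq:ode}
\phi''+\big((d-1)\coth r+e\tanh r\big)\phi'+(\lambda-\kappa^2\tanh^2r)\phi=0\,.
\end{equation}
In the variable $e^{-2r}$ this equation has a regular singular point at $0$. The characteristic decay rates are the roots of $\alpha(Q-\alpha)=\lambda-\kappa^2$. They are real, since otherwise $\phi$ would change sign, and Frobenius' theorem gives \eqref{eq:asymp}. Finally, $s/A\to1/Q$, so \eqref{eq:slope} and \eqref{eq:lambdaB} give $\alpha\geq\lambda/Q\geq|\kappa|$.
\end{proof}

In particular, $\pi$ is square integrable if and only if $\alpha>Q/2$.

\begin{proof}[Proof of Theorem \ref{mono}]
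The function $u_\rho^2$ is real analytic, not identically zero, and vanishes at infinity. Hence its level sets are null sets, and it has only finitely many critical values above any positive number. So $\tau:=\ln u_\rho^*$ is continuous and strictly decreasing, and $E_s:=\{T>\tau(s)\}$ is relatively compact in $\{u_\rho>0\}$ and has volume $s$. The functions
$$
Z_\pm(s):=\int_{E_s}\Div W_\pm\,dm
$$
are continuous and are $O(s)$ as $s\to0$.

Suppose that $\tau(s)$ is a regular value. This excludes only finitely many $s$ in each bounded interval. With $\nu=-\nabla T/|\nabla T|$, put
$$
N=\int_{\partial E_s}|\nabla T|^{-1}\,,\qquad Y=\int_{\partial E_s}|\nabla T|\,,\qquad P=\int_{\partial E_s}V\cdot\nu\,.
$$
The divergence theorem gives $Z_\pm=Y\pm P$, and the co-area formula gives $-\tau'=1/N$. By the Schwarz inequality and the isoperimetric inequality,
\begin{equation}\label{eq:iso}
NY\geq|\partial E_s|^2\geq A(s)^2\,.
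\end{equation}
A second application of the Schwarz inequality gives
$$
\int_{\partial E_s}\frac{W_+\cdot W_-}{|\nabla T|}=Y-\int_{\partial E_s}\frac{|V|^2}{|\nabla T|}\leq Y-\frac{P^2}Y=\frac{Z_+Z_-}Y\,.
$$
From \eqref{eq:pde} and the co-area formula we conclude that
\begin{equation}\label{eq:riccati}
Z_\pm'=\frac1N\int_{\partial E_s}\frac{\Div W_\pm}{|\nabla T|}\leq\lambda\pm B+\frac{Z_+Z_-}{NY}\,.
\end{equation}

Let $D=\max\{Z_+-Z_+^0,\,Z_--Z_-^0,\,0\}$. Since $Z_++Z_-=2Y>0$, either both $Z_\pm$ are positive or their product is nonpositive. In both cases \eqref{eq:iso} and $Z^0_\pm\geq0$ imply
$$
\frac{Z_+Z_-}{NY}\leq\frac{(Z_+^0+D)(Z_-^0+D)}{A^2}\,.
$$
Subtracting \eqref{eq:model} from \eqref{eq:riccati} and integrating, we obtain
$$
D(s)\leq\int_0^s\frac{Z_+^0+Z_-^0+D}{A^2}\,D\,ds'\,.
$$
The fraction is integrable at $0$, so $D=0$ by Gronwall's lemma. Therefore
\begin{equation}\label{eq:final}
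-\tau'=\frac1N\leq\frac Y{A^2}\leq\frac{Z_+^0+Z_-^0}{2A^2}=-(\ln\phi^*)'\,,
\end{equation}
which proves the monotonicity.

Suppose that $u_\rho^*=\phi^*$ on an interval, which we may take to correspond to regular values. Then equality holds there in \eqref{eq:iso} and \eqref{eq:final}. So each $E_s$ is a ball, and on its boundary $|\nabla T|$ has the constant value $(Z_+^0+Z_-^0)/(2A)$. Fix one of these balls, with center $x_0$, and define $r(x)$ near its boundary by $u_\rho(x)=\phi(r(x))$. On the boundary $r(x)$ equals the radius, it increases outwards, and $|\nabla r|=1$ by \eqref{eq:slope}. Hence $r(x)=\dist(x,x_0)$ near the boundary. By analyticity, $u_\rho(x)^2=|\langle\psi_x,\psi_{x_0}\rangle|^2$ on all of $X$. In particular $\langle\psi_{x_0},\rho\psi_{x_0}\rangle=1$, so $\rho$ is coherent.
\end{proof}

\section{Hardy--Littlewood--Sobolev inequalities on the boundary}\label{sec:hls}

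\subsection{Known inequalities}

By the triangle inequality, $\dist(r\omega,r\omega')-2r$ is nonincreasing in $r$. We denote its limit by $2\ln\delta(\omega,\omega')$. For example, $\delta=\frac12|\omega-\omega'|$ in the real case and $\delta^2=\frac12|1-\omega\cdot\overline{\omega'}|$ in the complex case. For $0<\alpha<Q/2$ the kernel $\delta^{-2\alpha}$ is integrable. The sharp Hardy--Littlewood--Sobolev inequality states that
\begin{equation}\label{eq:hls}
\left|\iint_{\Sph\times\Sph}\frac{\overline{f(\omega)}f(\omega')}{\delta(\omega,\omega')^{2\alpha}}\,d\omega\,d\omega'\right|\leq\|f\|_{Q/(Q-\alpha)}^2\iint_{\Sph\times\Sph}\frac{d\omega\,d\omega'}{\delta(\omega,\omega')^{2\alpha}}\,.
\end{equation}
It holds for all such $\alpha$ in the real case \cite{Li2} and in the complex case \cite{FL}, for $\alpha\geq2$ in the quaternionic case \cite{CLZ1}, and for $\alpha\geq6$ in the octonionic case \cite{CLZ2}.

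\subsection{An inequality with two parameters}

In this subsection $\Sph$ is the unit sphere of $\C^n$, $n\geq1$, and powers are principal values.

\begin{theorem}\label{twisted}
Let $a,b\geq0$ with $0<\alpha:=a+b<n$, and set
$$
\cK(f):=\iint_{\Sph\times\Sph}\frac{\overline{f(\omega)}\,f(\omega')}{(1-\omega\cdot\overline{\omega'})^a\,(1-\overline\omega\cdot\omega')^b}\,d\omega\,d\omega'\,.
$$
Then, for all $f\in C(\Sph)$,
$$
0\leq\cK(f)\leq\cK(1)\,\|f\|^2_{2n/(2n-\alpha)}\,,\qquad\cK(1)=\frac{\Gamma(n)\Gamma(n-\alpha)}{\Gamma(n-a)\Gamma(n-b)}\,.
$$
\end{theorem}

The case $a=b$ is the theorem of Frank and Lieb. For $a\neq b$, replacing the kernel by its modulus gives a strictly larger constant.

\begin{proof}
By dominated convergence in the parameters we may assume that $a,b>0$. Put $\sigma=n-\alpha$ and $q_*=2n/\alpha>2$.

\emph{Step 1. Diagonalization.} Let $\mathcal Y_{jk}$ be the space of spherical harmonics of degree $j$ in $\omega$ and degree $k$ in $\overline\omega$. The nonzero ones among these spaces are inequivalent irreducible representations of U($n$), and they span $L^2(\Sph)$. For $Y\in\mathcal Y_{jk}$ and $i\geq0$,
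$$
\int_\Sph(\omega\cdot\overline{\omega'})^{j+i}(\overline\omega\cdot\omega')^{k+i}\,Y(\omega')\,d\omega'=\frac{(j+i)!\,(k+i)!}{i!\,(n)_{j+k+i}}\,Y(\omega)\,,
$$
and the integral vanishes for all other pairs of exponents. Here $(x)_j=x(x+1)\cdots(x+j-1)$. To see this, replace $\omega'$ by a standard complex Gaussian vector and apply Wick's rule; contractions within $Y$ vanish because $Y$ is harmonic.

We insert a factor $t<1$ in front of both scalar products in the kernel, expand in binomial series and let $t\to1$. By Gauss' summation formula, the eigenvalue on $\mathcal Y_{jk}$ is
$$
\sum_{i\geq0}\frac{(a)_{j+i}(b)_{k+i}}{i!\,(n)_{j+k+i}}=\frac{\Gamma(n)\Gamma(\sigma)}{\Gamma(n-a)\Gamma(n-b)}\,\frac1{\mu_{jk}}\,,\qquad\mu_{jk}:=\frac{(n-b)_j(n-a)_k}{(a)_j(b)_k}\,.
$$
This proves the positivity of $\cK$ and the formula for $\cK(1)$. Note that
\begin{equation}\label{eq:ratio}
\frac{\mu_{j+1,k}}{\mu_{jk}}=1+\frac\sigma{a+j}\,,\qquad\frac{\mu_{j,k+1}}{\mu_{jk}}=1+\frac\sigma{b+k}\,.
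\end{equation}
For $g=\sum g_{jk}$ with $g_{jk}\in\mathcal Y_{jk}$, let
\begin{equation}\label{eq:dual}
\cE(g):=\sum_{j,k}\mu_{jk}\|g_{jk}\|_2^2=\cK(1)\sup_{0\neq f\in C(\Sph)}\frac{|\langle f,g\rangle|^2}{\cK(f)}\,.
\end{equation}
By duality it suffices to prove $\|g\|_{q_*}^2\leq\cE(g)$.

\emph{Step 2. Subcritical maximizers.} Let $2<q<q_*$. The kernel belongs to $L^{q/2}$ in each variable, uniformly in the other, so Young's inequality gives $\cK(f)\leq C\|f\|_{q'}^2$. By \eqref{eq:dual},
$$
S_q:=\sup\{\|g\|_q:\ \cE(g)=1\}<\infty\,.
$$
Since $\mu_{jk}\to\infty$ as $j+k\to\infty$, the form domain of $\cE$ embeds compactly into $L^2$ and, by interpolation with a larger subcritical exponent, into $L^q$. So there is a maximizer $g$. We claim that
\begin{equation}\label{eq:center}
\int_\Sph\omega\,|g|^q\,d\omega=0\,.
\end{equation}

For a unit vector $v\in\C^n$ let $U_t=\exp(tv)$ act on $\Sph$, and put $j_t(\omega)=\cosh t+(\sinh t)\,\omega\cdot\overline v$. The Jacobian of $U_t$ is $|j_t|^{-2n}$, and
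$$
1-U_t\omega\cdot\overline{U_t\omega'}=\frac{1-\omega\cdot\overline{\omega'}}{j_t(\omega)\,\overline{j_t(\omega')}}\,.
$$
Set $f_t=j_t^{\,b-n}\,\overline{j_t}^{\,a-n}f\circ U_t$ and $g_t=j_t^{-a}\,\overline{j_t}^{\,-b}g\circ U_t$. Changing variables gives $\cK(f_t)=\cK(f)$ and $\langle f_t,g_t\rangle=\langle f,g\rangle$, so $\cE(g_t)=1$ by \eqref{eq:dual}. It follows that
$$
\|g_t\|_q^q=\int_\Sph|j_{-t}|^{q\alpha-2n}|g|^q\,d\omega
$$
is maximal at $t=0$. Since $q\alpha\neq2n$ and $v$ is arbitrary, differentiation gives \eqref{eq:center}.

\emph{Step 3. Second variation.} We have $\omega_l\mathcal Y_{jk}\subset\mathcal Y_{j+1,k}\oplus\mathcal Y_{j,k-1}$ and $\sum_l|\omega_l|^2=1$. The form $g\mapsto\sum_l\cE(\omega_lg)$ is U($n$)-invariant, and hence diagonal with respect to the $\mathcal Y_{jk}$. So \eqref{eq:ratio} gives the first of the following bounds, and the second follows in the same way:
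\begin{equation}\label{eq:mult}
\begin{split}
\sum_l\cE(\omega_lg)&\leq\sum_{j,k}\Big(1+\frac\sigma{a+j}\Big)\cE(g_{jk})\,,\\
\sum_l\cE(\overline{\omega_l}g)&\leq\sum_{j,k}\Big(1+\frac\sigma{b+k}\Big)\cE(g_{jk})\,.
\end{split}
\end{equation}

Let $h$ be one of the $2n$ functions $a\omega_l+b\overline{\omega_l}$ and $i(a\omega_l-b\overline{\omega_l})$. By \eqref{eq:center}, $\int h|g|^q\,d\omega=0$. Expanding $\|(1+\epsilon h)g\|_q^2\leq S_q^2\,\cE((1+\epsilon h)g)$ to second order in $\epsilon\in\R$, we get
$$
\cE(hg)\geq\|g\|_q^{-q}\int_\Sph\big(|h|^2+(q-2)(\re h)^2\big)|g|^q\,d\omega\,.
$$
We sum over $h$, using $\sum_h|h|^2=2(a^2+b^2)$, $\sum_h(\re h)^2=\alpha^2$ and
$$
\sum_h\cE(hg)=2\sum_l\big(a^2\cE(\omega_lg)+b^2\cE(\overline{\omega_l}g)\big)\,.
$$
With \eqref{eq:mult} and $\cE(g)=1$, this gives
$$
\frac{(q-2)\alpha^2}2\leq\sigma\sum_{j,k}\Big(\frac{a^2}{a+j}+\frac{b^2}{b+k}\Big)\cE(g_{jk})\,.
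$$
Since $\sigma\alpha=(q_*-2)\alpha^2/2$, this is the same as
$$
\sigma\sum_{j,k}\Big(\frac{aj}{a+j}+\frac{bk}{b+k}\Big)\cE(g_{jk})\leq\frac{\alpha^2}2\,(q_*-q)\,.
$$
Hence $\cE(g-g_{00})\leq C(q_*-q)$, with $C$ independent of $q$. As $g_{00}$ is a constant of modulus at most $1$,
$$
S_q=\|g\|_q\leq1+S_q\sqrt{C(q_*-q)}\,.
$$
Thus $\limsup_{q\uparrow q_*}S_q\leq1$. Letting $q\uparrow q_*$ in the definition of $S_q$ completes the proof.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{main2}}

By assumption $\phi>0$ and $\alpha\leq Q/2$, so $q:=Q/\alpha\geq2$. Let $\cH_0$ be the linear span of the coherent states, which is dense in $\cH$.

\emph{Step 1. Boundary values.} For $y\in X$, the quantity $\dist(r\omega,y)-r$ converges to a Busemann function as $r\to\infty$, uniformly in $\omega$. The phase in \eqref{eq:overlap} also converges uniformly. By \eqref{eq:asymp}, for every $\psi\in\cH_0$ the limit
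$$
\psi^\infty(\omega):=\lim_{r\to\infty}\frac{\langle\psi_{r\omega},\psi\rangle}{\phi(r)}
$$
exists uniformly. By \eqref{eq:mean}, $\int_\Sph\psi^\infty\,d\omega=\langle\psi_o,\psi\rangle$.

Let $\rho=\sum_i|\eta_i\rangle\langle\eta_i|$ be a finite sum with $\eta_i\in\cH_0$ and $\Tr\rho=1$. Then $u_\rho(r\omega)/\phi(r)$ converges uniformly to $\gamma(\omega):=(\sum_i|\eta_i^\infty(\omega)|^2)^{1/2}$. Let $M(t)$ be the measure of $\{\phi^*>t\}$. Since $s(r)$ is asymptotic to a multiple of $e^{Qr}$, \eqref{eq:asymp} implies that $M(t/c)/M(t)\to c^q$ as $t\to0$, for every $c>0$. Outside a large ball, $u_\rho$ lies between $(\gamma-\epsilon)_+\phi$ and $(\gamma+\epsilon)\phi$. Integrating in polar coordinates and letting $\epsilon\to0$, we find
\begin{equation}\label{eq:tail}
\lim_{t\to0}\frac{m(\{u_\rho>t\})}{M(t)}=\int_\Sph\gamma^q\,d\omega\,.
\end{equation}
Suppose that $u_\rho^*/\phi^*$ takes the value $c$ somewhere. By Theorem \ref{mono}, $m(\{u_\rho>t\})\geq M(t/c)$ for all small $t$, and so $c\leq\|\gamma\|_q$. With the triangle inequality in $L^{q/2}$ we obtain
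\begin{equation}\label{eq:reduction}
u_\rho^*\leq\Big(\sum_i\|\eta_i^\infty\|_q^2\Big)^{1/2}\phi^*\,.
\end{equation}

\emph{Step 2. We show that $\|\psi^\infty\|_q\leq\|\psi\|$ for $\psi\in\cH_0$.} First let $q=2$. By \eqref{eq:tail}, $\|\psi^\infty\|_2$ does not change when $\psi$ is replaced by $\pi(g)\psi$. By polarization, the Hermitian form $(\eta,\psi)\mapsto\int\overline{\eta^\infty}\psi^\infty\,d\omega$ on $\cH_0$ is $G$-invariant. It agrees with $\langle\eta,\psi\rangle$ when $\eta=\psi_o$. By invariance it does so for every coherent state $\eta$, and then for all $\eta\in\cH_0$. So $\|\psi^\infty\|_2=\|\psi\|$.

Now let $q>2$. Then $\ell=0$ in \eqref{eq:asymp}. For $f\in C(\Sph)$ put
$$
\xi_r:=\frac1{\phi(r)}\int_\Sph f(\omega)\psi_{r\omega}\,d\omega\,.
$$
Then $\langle\xi_r,\psi\rangle\to\int\overline f\psi^\infty\,d\omega$. Because $\dist(r\omega,r\omega')\geq2r+2\ln\delta(\omega,\omega')$,
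$$
\phi(r)^{-2}|\langle\psi_{r\omega},\psi_{r\omega'}\rangle|\leq C\,\delta(\omega,\omega')^{-2\alpha}\,.
$$
By \eqref{eq:overlap}, \eqref{eq:asymp} and dominated convergence, $\|\xi_r\|^2\to c'\cK(f)$ with $c'>0$ independent of $f$. In the complex case, $\cK$ is the form of Theorem \ref{twisted} with
\begin{equation}\label{eq:ab}
a=\tfrac12(\alpha+\kappa)\,,\qquad b=\tfrac12(\alpha-\kappa)\,,
\end{equation}
and these numbers are nonnegative by Lemma \ref{model}. In the other cases, $\cK$ is the form on the left side of \eqref{eq:hls}. For $f=1$ we have $\xi_r=\psi_o$, so $c'=1/\cK(1)$.

We claim that $\cK(f)\leq\cK(1)\|f\|_{q'}^2$. In the complex case this is Theorem \ref{twisted}, and in the real case it is \eqref{eq:hls}. In the remaining cases $\phi$ is a nonconstant positive definite spherical function with eigenvalue $\alpha(Q-\alpha)$. By Kostant's theorem \cite{Ko}, such a function with $0<\alpha<Q/2$ exists only if $\alpha\geq2$ in the quaternionic case and $\alpha\geq6$ in the octonionic case. These are the ranges in which \eqref{eq:hls} is known, and the claim follows. Thus
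$$
\Big|\int_\Sph\overline f\psi^\infty\,d\omega\Big|\leq\|\psi\|\lim_{r\to\infty}\|\xi_r\|\leq\|\psi\|\,\|f\|_{q'}\,,
$$
which completes Step 2.

\emph{Step 3. Conclusion.} Step 2 and \eqref{eq:reduction} give $u_\rho^*\leq\phi^*$ for the density matrices of Step 1. These are dense in trace norm among all density matrices. Convergence in trace norm implies uniform convergence of $u_\rho$ and hence of $u_\rho^*$, so the inequality holds for every $\rho$.

If $u_\rho^*(s)=\phi^*(s)$ for one $s$, then by Theorem \ref{mono} equality holds on $[s,\infty)$ and $\rho$ is coherent. Otherwise $u_\rho^*<\phi^*$ everywhere, which gives the strict inequality for the distribution functions. The statement about nondecreasing $\Phi$ follows by integrating against $d\Phi(t)$. Indeed, if the right side of \eqref{eq:main} is finite and nonzero, then $\Phi(0^+)=0$ and $d\Phi$ has positive mass in $(0,1)$. \qed

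\subsection{Proof of Theorem \ref{main}: sufficiency of (ii)}

Assume (ii). Coherent $\rho$ give equality in \eqref{eq:main}, so let $\rho$ be not coherent.

Suppose first that $\pi$ is not square integrable. If $\Phi'(0^+)\geq0$, then $\Phi$ is nondecreasing and Theorem \ref{main2} applies. Otherwise $\Phi(t)\leq-ct$ near $0$ with $c>0$. Theorem \ref{mono} gives $u_\rho^*\geq(\max u_\rho)\phi^*$, so both sides of \eqref{eq:main} equal $-\infty$.

Suppose now that $\pi$ is square integrable. By the orthogonality relations, $u_\rho^*$ and $\phi^*$ have the same $L^2$ norm. Their ratio starts at $\max u_\rho<1$. By Theorem \ref{mono} there is a point $s_1$ such that, with $t_1=\phi^*(s_1)^2$,
\begin{equation}\label{eq:cross}
\begin{split}
t_1<(u_\rho^*)^2<(\phi^*)^2&\qquad\text{on}\ (0,s_1)\,,\\
(\phi^*)^2<(u_\rho^*)^2<t_1&\qquad\text{on}\ (s_1,\infty)\,.
\end{split}
\end{equation}
Subtracting a linear function from $\Phi$ changes both sides of \eqref{eq:main} by the same finite amount. We may therefore assume that $\Phi$ is minimal at $t_1$. Then \eqref{eq:cross} gives $\Phi((u_\rho^*)^2)\leq\Phi((\phi^*)^2)$ pointwise, and \eqref{eq:main} follows.

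If the two integrals are finite and equal, the pointwise inequality is an equality for every $s$. By convexity, $\Phi$ is then constant between $t_1$ and $\phi^*(s)^2$ for every $s$, and hence on $[0,1]$. So the original $\Phi$ was linear. \qed

\subsection{Proof of Theorem \ref{main}: necessity of (ii)}

Suppose that $\phi(r_1)=0$ for some $r_1>0$. Since $\phi$ is analytic and tends to zero, $\phi^2$ attains a positive maximum $t$ over $[r_1,\infty)$ at some $r_*>r_1$. We have $t<1$. Otherwise $\psi_o$ would be an eigenvector of $\pi(\exp r_*\omega)$, and $|\phi(kr_*)|=1$ for all integers $k$. We show that \eqref{eq:main} fails for $\Phi(y)=(y-t)_+$.

Fix $x_*=r_*\omega_*$ and put $\eta=\phi(r_*)(\psi_{x_*}-\phi(r_*)\psi_o)$, so that $\eta\perp\psi_o$. Let $\rho_\epsilon$ be the projection onto the span of $\psi_o+\epsilon\eta$. Uniformly in $x=r\omega$,
$$
u_{\rho_\epsilon}(x)^2=\phi(r)^2+2\epsilon\,\phi(r)\re\langle\psi_x,\eta\rangle+O(\epsilon^2)\,.
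$$
The set $E=\{\phi(r)^2>t\}$ is radial and lies in the ball of radius $r_1$. By \eqref{eq:mean}, the term linear in $\epsilon$ integrates to zero over $E$. Hence
$$
\int_E(u_{\rho_\epsilon}^2-t)_+\,dm\geq\int_E(u_{\rho_\epsilon}^2-t)\,dm=\int_X\Phi(\phi^2)\,dm+O(\epsilon^2)\,.
$$
At $x_*$ the coefficient of $\epsilon$ is $2t(1-t)>0$. So in a fixed neighborhood of $x_*$, disjoint from $E$, and for small $\epsilon>0$,
$$
u_{\rho_\epsilon}^2-t\geq c\,\epsilon-C(r-r_*)^2
$$
with $c,C>0$. This neighborhood contributes at least a positive multiple of $\epsilon^{3/2}$ to the left side of \eqref{eq:main}. For small $\epsilon$ this exceeds the loss $O(\epsilon^2)$. \qed

\subsection{The explicit form of (ii) and proof of Corollary \ref{affine}}\label{sec:list}

Let $\chi$ be trivial. If $\phi>0$, then Lemma \ref{model} shows that the spherical parameter $Q/2-\alpha$ is real. Conversely, a spherical function with real parameter is an average of a real power of the Poisson kernel, and so it is positive. This gives the first description in the introduction.

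In the complex case assume that $\phi>0$ and define $a,b\geq0$ by \eqref{eq:ab}. Then $\lambda=2n\alpha-4ab$. The substitution $\phi=(1-y)^{\alpha/2}h(y)$, $y=\tanh^2r$, turns \eqref{eq:ode} into
$$
y(1-y)h''+(n-(a+b+1)y)h'-ab\,h=0\,,\qquad h(0)=1\,.
$$
This gives \eqref{eq:list}. If $ab>0$ and $a+b>n$, then $h$ is unbounded as $y\to1$, contradicting \eqref{eq:asymp}. Conversely, the right side of \eqref{eq:list} is positive for $a,b\geq0$.

\begin{proof}[Proof of Corollary \ref{affine}]
With $\zeta=y+ix$ we have
$$
\langle\psi_{y,x},\psi_{y',x'}\rangle=(4yy')^\beta(\zeta+\overline{\zeta'})^{-2\beta}\,.
$$
Put $z=(\zeta-1)/(\zeta+1)$. After a change of the phases of the vectors, this overlap becomes $(1-|z|^2)^\beta(1-|z'|^2)^\beta(1-z\overline{z'})^{-2\beta}$. This is the overlap of the coherent states for the irreducible representation of the universal cover of SU(1,1) on the Hilbert space with reproducing kernel $(1-z\overline{z'})^{-2\beta}$. Both families are total, so they are unitarily equivalent. The representation satisfies (ii), and it is not square integrable for $\beta\leq\frac12$. Finally, $\{(1-|z|^2)^{2\beta}>t\}$ has measure $4\pi(t^{-1/(2\beta)}-1)$ with respect to $y^{-2}\,dy\,dx$. The corollary now follows from Theorem \ref{main2}.
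\end{proof}

\subsection{Limitations of the method}

One would like to know whether (ii) implies (i) for simple groups of any real rank. We do not prove this. Rank one enters through the equality in \eqref{eq:iso} for coherent states, which requires the gradient of the overlap to have constant length on each level set. In higher rank this fails, even for the holomorphic discrete series. We also do not treat $K$-types of dimension greater than one, for which the Husimi function is not a function on $G/K$.

\section{A Faber--Krahn-type inequality}\label{sec:fk}

We conclude with the analogue of the Nicola--Tilli inequality \cite{NT}, including the cases of equality.

\begin{proposition}
Assume \emph{(ii)}. For every density matrix $\rho$ and every measurable $E\subset X$ with $0<m(E)<\infty$,
$$
\int_E\langle\psi_x,\rho\psi_x\rangle\,dm(x)\leq\int_0^{m(E)}\phi^*(s)^2\,ds\,.
$$
Equality holds if and only if $\rho=|\psi_{x_0}\rangle\langle\psi_{x_0}|$ for some $x_0$ and $E$ is a ball centered at $x_0$, up to a null set.
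\end{proposition}

\begin{proof}
The left side is at most $\int_0^{m(E)}(u_\rho^*)^2\,ds$. Suppose that $\rho$ is not coherent. If $\pi$ is not square integrable, then $u_\rho^*<\phi^*$ everywhere. If $\pi$ is square integrable, then $\int_0^S((u_\rho^*)^2-(\phi^*)^2)\,ds$ vanishes at $S=0$ and $S=\infty$, and by \eqref{eq:cross} it is negative in between. In both cases the inequality is strict. For coherent $\rho$ the assertion follows because $\phi$ is strictly decreasing.
\end{proof}

\end{document}
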